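# Stability of the Prékopa–Leindler inequality with optimal dependence on the dimension and the weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the optimal $L^1$ stability constant in the Prékopa–Leindler inequality has order $\sqrt{n/(\lambda(1-\lambda))}$. This holds for every deficit when one function is log-concave, and for small deficits when both are arbitrary. The best previous bound was exponential in $n$. We deduce the optimal dimensional constant in the quantitative Wulff inequality for all sets of finite perimeter. We also prove, for $-1/n<p\le1$, the sharp dependence on $\lambda$ in Borell–Brascamp–Lieb stability predicted by Figalli, van Hintum and Tiba.

## 1. Results

Fix $0<\lambda<1$. Let $M_p(a,b)=((1-\lambda)a^p+\lambda b^p)^{1/p}$, with $M_0(a,b)=a^{1-\lambda}b^\lambda$, and $M_p(a,b)=0$ if $ab=0$. We consider measurable $f,g,h:\mathbb R^n\to[0,\infty)$ and $\varepsilon>0$ such that
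$$
h((1-\lambda)x+\lambda y)\ge M_p(f(x),g(y))\ \ \forall x,y,\qquad \int f=\int g=1,\qquad \int h\le 1+\lambda(1-\lambda)\varepsilon. \tag{H$_p$}
$$
The Borell–Brascamp–Lieb inequality states that $\int h\ge1$ for $p\ge-1/n$. The case $p=0$ is the Prékopa–Leindler inequality. Ishige, Liu and Salani [ILS] proved these inequalities by diffusion and singled out their stability as an open challenge. Put
$$d(f,g)=\inf_v\|f(\cdot+v)-g\|_1 .$$

### Best previous results

- Figalli, van Hintum and Tiba [FHT2] proved for $p>-1/n$ that, up to translation, $f$ and $g$ are within $C_{n,p,\lambda}\sqrt\varepsilon$ of one $p$-concave function. They predicted that the constant can be taken independent of $\lambda$. They proved this when one function is $p$-concave, with constant $n^{O(n)}$ for $p=0$.
- Machado and Ramos [MR] obtained $d(f,g)\le e^{Cn}\sqrt\varepsilon$ when $p=0$ and one function is log-concave.
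- For the Wulff inequality (Corollary 2 below), Figalli, Maggi and Pratelli [FMP] obtained a constant of order $n^{8.5}$. For convex $E$, Kolesnikov and Milman [KM] obtained $n^{11/4}$, and Harutyunyan [H] conjectured the order $n$. The convex case of that conjecture can now be deduced from the logarithmic Minkowski inequality of [LSX], which concerns convex bodies only.

### New results

**Theorem 1.** There are an absolute constant $C$ and numbers $\varepsilon_n>0$ with the following property. Assume (H$_0$) and one of the following:

- (a) $f$ or $g$ is log-concave;
- (b) $\varepsilon\le\varepsilon_n$.

Then there are a log-concave $\ell$ and a vector $v$ with
$$\|f(\cdot+v)-\ell\|_1+\|g-\ell\|_1\le C\sqrt{n\varepsilon}.$$

**Corollary 2.** Let $K\subset\mathbb R^n$ be a convex body with $0$ in its interior and support function $h_K$. Let $E$ have finite perimeter and $|E|=|K|$, and put $P_K(E)=\int_{\partial^*E}h_K(\nu)$. Then
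$$\inf_v\frac{|E\,\triangle\,(K+v)|}{|K|}\le Cn\sqrt{\frac{P_K(E)}{n|K|}-1}.$$

**Theorem 3.** Assume (H$_p$) with $-1/n<p\le1$ and $\lambda\le1/2$. Then there is a $p$-concave $\ell$ such that
$$\|g-\ell\|_1\le C_{n,p}\,\varepsilon,\qquad d(f,g)\le C_{n,p}\sqrt\varepsilon .$$

**Optimality.** Take $f=1_{[0,1]^n}$, $g=(1+t)^{-n}1_{[0,1+t]^n}$ and the least admissible $h$. As $t\to0$, we have $\varepsilon\sim nt^2/2$ and $d(f,g)\sim2nt$ for every $\lambda$. So Theorem 1 is optimal simultaneously in $n$, $\lambda$ and $\varepsilon$. Comparing the unit cube with boxes of sides $e^{\pm t}$ shows that the order $n$ in Corollary 2 is optimal. An interval with a small hole shows that the linear bound in Theorem 3 is optimal.

We do not prove a polynomial lower bound for $\varepsilon_n$, and we do not treat $p$-concave approximation for $p>1$.

### Tools and credit

The optimal dimensional order uses two recent preprints.

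**(A)** (Letwin [L, Theorem 1.2]; up to the constant, this also follows from [BKL].) If $Y$ is isotropic and log-concave and $M$ is symmetric, then $\operatorname{Var}(Y\cdot MY)\le8\|M\|_{HS}^2$. Consequently $\|\mathbb E\,(z\cdot Y)\,Y\otimes Y\|_{HS}^2\le8|z|^2$.

**(B)** (Liu–Sun–Xiong [LSX, Theorem 1.5], building on [O].) For a convex body $K\subset\mathbb R^N$, $N\ge2$, with $0$ in its interior, put $\Psi(K)=\min_\xi\int_Ke^{-\xi\cdot x}dx$. The minimizer $\xi_K$ is the vector for which this weight has barycenter $0$. For any two such bodies and any $q>0$,
$$\frac1N\int_{\partial K}h_L(\nu)^q\,h_K(\nu)^{1-q}e^{-\xi_K\cdot x}\ge\Psi(K)^{1-q/N}\Psi(L)^{q/N}.$$

Without (B), our proof gives Theorem 1 with $Cn\sqrt\varepsilon$. Theorem 3 needs neither (A) nor (B); see the end of Section 2.

Driving two stochastic localizations by one Brownian motion is Eldan's idea [E, §5]; he used it for Wasserstein estimates. The main new step is to obtain total variation estimates from this coupling with no loss. It rests on the exponential decay of the expected boundary term $S$ defined below. Section 4 combines simplex subdivision, as in [FHT1], with Ruzsa's use of Plünnecke's inequality [R]. Section 5 matches heights as in [FHT2, MR].

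In Sections 2 and 3, $C$ and $c$ denote positive absolute constants.

## 2. A boundary estimate

Let $\ell=e^{-V}1_K$ be a probability density, where $K\subset\mathbb R^N$ is a convex body and $V$ is a polynomial of degree at most two with Hessian $Q\ge0$. Let $b$ and $\Sigma$ be its barycenter and covariance. By the divergence theorem,
$$S(\ell):=\int_{\partial K}\big((x-b)\cdot\nu\big)\,\ell=N-\operatorname{tr}(Q\Sigma)\in[0,N].$$

**Lemma 4.** For every $u\in\mathbb R^N$,
$$\int_{\partial K}\frac{(u\cdot\nu)^2}{(x-b)\cdot\nu}\,\ell\le|\Sigma^{-1/2}u|^2,\qquad\text{and hence}\qquad \int_{\partial K}|u\cdot\nu|\,\ell\le\sqrt{S(\ell)}\,|\Sigma^{-1/2}u| .$$

*Proof.* First let $N\ge2$ and $V$ be affine, and translate so that $b=0$. Then $\nabla V=\xi_K$. The two sides of (B) agree at $q=0$. Differentiating there, with $L=K+tu$ and $t$ small, gives
$$\int_{\partial K}(x\cdot\nu)\log\Big(1+t\frac{u\cdot\nu}{x\cdot\nu}\Big)\ell\ \ge\ \log\frac{\Psi(K+tu)}{\Psi(K)} .$$
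The right side equals
$$-t\,\xi_K\cdot u+\min_\zeta\Big(-t\,\zeta\cdot u+\log\int e^{-\zeta\cdot x}\ell\Big)=-t\,\xi_K\cdot u-\frac{t^2}2|\Sigma^{-1/2}u|^2+O(t^3).$$
The terms of order $t$ agree by the divergence theorem. The terms of order $t^2$ give the first claim.

For general $V$, apply this case to the body $\{(x,z):x\in K,\ V(x)\le z\le M\}$, with density proportional to $e^{-z}$ and the vector $(u,s)$. Keep only the lateral boundary, where the normal is $(\nu,0)$, and let $M\to\infty$. The left side tends to the desired integral. The limit of the right side has minimum $|\Sigma^{-1/2}u|^2$ over $s$, by the Schur complement formula.

The second claim follows by Cauchy–Schwarz. ∎

**Lemma 5.** With $r=|\Sigma^{-1/2}u|$,
$$q:=\int_{\{x+u\notin K\}}\ell\ \le\ C\big(\sqrt{S(\ell)}\,r+N^{1/3}r^{4/3}\big).$$

*Proof.* We may assume $b=0$ and $\Sigma=I$. Then $Q\le I$ by the Brascamp–Lieb variance inequality. By shortening $u$ we may assume $q\le1/2$.

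For $0\le t\le1$, let $\ell^t$ be $\ell$ conditioned on $K_t=K\cap(K-tu)$, with barycenter $b^t$ and covariance $\Sigma^t$. The one-dimensional marginals of $\ell$ have density at most $1$, and $\ell^t\le2\ell$. Hence $\Sigma^t\ge cI$.

The conditioning changes the mean of any function by at most $2\sqrt q$ standard deviations. Apply this to linear functions and, using (A), to $x\cdot Qx$. We get
$$S(\ell^t)-S(\ell)=\int (x\cdot Qx)(\ell-\ell^t)+b^t\cdot Qb^t\le C\sqrt{Nq}.$$
Integration along lines parallel to $u$ and Lemma 4 now give
$$q=\int_0^1\!\!\int_{\partial K_t}(u\cdot\nu)_+\,\ell\ dt\le Cr\big(S(\ell)+\sqrt{Nq}\big)^{1/2}.$$
Solving for $q$ proves the lemma. ∎

*Remark.* Elementary one-dimensional estimates give $(x-b)\cdot\nu\ge c|\Sigma^{1/2}\nu|$. So the first inequality of Lemma 4 holds without (B), with an extra factor $CN$. Also, (A) is classical with a constant depending on $N$. These substitutes justify the statements made after (B).

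## 3. The coupling argument

**Proposition 6.** Let $\mu$ be a multiple of $e^{-\xi\cdot x}dx$ on $\mathbb R^N$, and let $\eta>0$. Let $A,B$ be compact sets with
$$\mu(A)=\mu(B)=1,\qquad \mu((1-\lambda)A+\lambda B)\le1+\lambda(1-\lambda)\eta^2 .$$
Put $K=\operatorname{co}B$ and $\theta=\mu(K\setminus B)$. Then some $v$ satisfies
$$\mu(A\,\triangle\,(B+v))+|\xi\cdot v|\le C\sqrt N\,\eta+C_N\theta .$$

*Proof.* We may assume that $\sqrt N\eta$ is below a small absolute constant and that $\theta$ is small in terms of $N$; otherwise take $v=0$. In this proof, $f,g,h$ denote the densities of $\mu$ restricted to $A$, $B$ and $(1-\lambda)A+\lambda B$. Put
$$t_0=100\eta^2,\qquad t_k=t_0+k,\qquad m=\lceil13\log(1/\eta)\rceil,\qquad T=t_m .$$

**Step 1: the process.** Let $W$ be a standard Brownian motion in $\mathbb R^N$. We construct probability densities $f_t,g_t$ with barycenters $a_t,b_t$ and covariances $\Sigma_t',\Sigma_t$. Write $|u|_t=|\Sigma_t^{-1/2}u|$ and, for an adapted process $z$,
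$$L^z_t(x)=\exp\Big(\int_0^t\Sigma_s^{-1/2}(x-z_s)\cdot dW_s-\frac12\int_0^t|x-z_s|_s^2\,ds\Big).$$
We require
$$f_t=fL^a_t,\qquad g_t=gL_t^b,\qquad h_t=hL_t^{(1-\lambda)a+\lambda b}.$$
Each $-\log L_t^z$ is quadratic in $x$, with Hessian $Q_t=\int_0^t\Sigma_s^{-1}ds$. As in [E], this is a finite-dimensional stochastic differential equation with smooth coefficients. It has a solution up to a possible explosion time, and $f_t,g_t$ keep mass one. Itô's formula gives
$$da=\Sigma'\Sigma^{-1/2}dW,\qquad db=\Sigma^{1/2}dW,\qquad d\Sigma=\sum_i\Sigma^{1/2}H_i\Sigma^{1/2}dW_i-\Sigma\,dt. \tag{1}$$
Here $H_i=\int\tilde x_i\,\tilde x\otimes\tilde x\,g_t$ and $\tilde x=\Sigma_t^{-1/2}(x-b_t)$.

The process $\theta_t=\int_{K\setminus B}L_t^b\,d\mu$ is a nonnegative supermartingale. Let $\ell_t$ be the density of $(1+\theta_t)^{-1}L^b_t\,\mu|_K$. It has the form considered in Section 2, and $g_t\le(1+\theta_t)\ell_t$.

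In isotropic coordinates for $\ell_t$, the moments of $g_t$ and $\ell_t$ of order at most three differ by $O_N(\sqrt{\theta_t})$ when $\theta_t\le1$. By (A), there is therefore $\theta_*=\theta_*(N)\in(0,1)$ such that
$$\sum_iH_i^2\le9I\quad\text{whenever }\theta_t\le\theta_* .$$
Stop all processes at $\sigma=T\wedge\inf\{t:\theta_t\ge\theta_*\}$. Then $\mathbb P(\sigma<T)\le\theta/\theta_*$.

Fix $s$. For $t\ge s$, put $R_t=\Sigma_t^{-1/2}\Sigma_s^{1/2}$ and $P_t=R_t^{\mathsf T}R_t$. By (1),
$$dP=-\sum_iR^{\mathsf T}H_iR\,dW_i+R^{\mathsf T}\Big(I+\sum_iH_i^2\Big)R\,dt .$$
For $G\ge0$ and symmetric $H$, diagonalizing $G$ shows that $\operatorname{tr}(G^jHG^kH)\le\operatorname{tr}(G^{j+k}H^2)$. So for every integer $q\ge1$, the drift of $\operatorname{tr}P^q$ is at most $10q^2\operatorname{tr}P^q$.

The case $q=1$, $s=0$ shows that $\Sigma_t^{-1}$ is pathwise bounded, so there is no explosion up to time $\sigma$. The case $q=\lfloor\eta^{-1/4}\rfloor$ and the maximal inequality give
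$$\mathbb P\big(\|P_t\|_{op}>2\text{ for some }t\in[s,s+\sqrt\eta]\big)\le e^{10}N2^{-q}\le\eta^3. \tag{2}$$

Next, $S_t'=N-\operatorname{tr}(Q_t\Sigma_t)$ has drift $-S'_t$. Since $\Sigma_t\le(1+\theta_t)\operatorname{Cov}(\ell_t)$, we have $0\le S(\ell_t)\le S_t'+N\theta_t$. Thus $e^tS'_t$, stopped at $\sigma$, is a bounded martingale. Optional stopping gives
$$\mathbb E[S(\ell_t);\,t\le\sigma]\le Ne^{-t}+N\,\mathbb E\theta_{t\wedge\sigma}\le N(e^{-t}+\theta). \tag{3}$$

**Step 2: the deficit controls the displacement.** Let $\mathsf h$ denote differential entropy. Suppose $(X,Y)$ is the Brenier coupling of two bounded, compactly supported densities, and $Z=(1-\lambda)X+\lambda Y$. McCann's Jacobian identity [Mc], the concavity of $\det^{1/N}$ and Jensen's inequality give
$$\mathsf h(Z)\ge(1-\lambda)\mathsf h(X)+\lambda\mathsf h(Y)+N\Phi\Big(\frac{\mathsf h(Y)-\mathsf h(X)}N\Big), \tag{4}$$
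where $\Phi(z)=\log(1-\lambda+\lambda e^z)-\lambda z\ge c\lambda(1-\lambda)\min(z^2,1)$.

Given the Brownian path, sample $(X,Y)$ from the Brenier coupling of $f_\sigma$ and $g_\sigma$. Let $\mathbb E_t$ denote conditional expectation given the path up to $t$. For bounded $\varphi$, the processes $\int\varphi f_t$ and $\int\varphi g_t$ are martingales. So $X$ and $Y$ have conditional densities $f_t$ and $g_t$. Put
$$F=X-Y,\qquad F_t=\mathbb E_tF=a_t-b_t,\qquad \Delta_t=1_{\{t<\sigma\}}\,\mathbb E_t|F-F_t|_t^2 .$$
The definition of the weights gives
$$\log h_\sigma(Z)=(1-\lambda)\log f_\sigma(X)+\lambda\log g_\sigma(Y)+\frac{\lambda(1-\lambda)}2\int_0^\sigma|F-F_t|_t^2\,dt .$$
Conditionally on the path, Gibbs' inequality gives $\log\int h_\sigma\ge\mathsf h(Z)+\mathbb E_\sigma\log h_\sigma(Z)$. Combining this with (4) and $\mathbb E\int h_\sigma\le\int h$, we obtain
$$\mathbb E\int_0^T\Delta_t\,dt\le2\eta^2. \tag{5}$$

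**Step 3: the covariance of $f_t$.** Since $A$ is arbitrary, $\Sigma'_t$ may be very large. Let
$$\tau=\sigma\wedge\inf\{t\ge t_0:\ \|\Sigma_t^{-1/2}\Sigma'_t\Sigma_t^{-1/2}\|_{op}\ge4\}.$$
On $\{\tau<\sigma\}$, comparing standard deviations in an extremal direction gives $\Delta_\tau\ge1$. If also $s\le\tau\le s+\sqrt\eta$, then outside the event in (2),
$$1\le2\,\mathbb E_\tau|F-F_\tau|_s^2\le2\,\mathbb E_\tau|F-F_s|_s^2 .$$
Hence $\mathbb P(s\le\tau\le s+\sqrt\eta,\ \tau<\sigma)\le2\mathbb E\Delta_s+\eta^3$. Integrating over $s\in[0,T]$ gives
$$\mathbb E[\tau\wedge\sqrt\eta;\ \tau<\sigma]\le5\eta^2. \tag{6}$$
In particular, the event $\mathcal G=\{\tau=T\}$ has probability at least $9/10$.

Put $\Gamma=\Sigma^{-1/2}(\Sigma'-\Sigma)\Sigma^{-1/2}$. The identity $\Sigma'_t-\Sigma_t=\operatorname{Cov}_t(X,F)+\operatorname{Cov}_t(F,Y)$ gives $\|\Gamma_t\|_{HS}\le3\sqrt{\Delta_t}$ for $t_0\le t<\tau$.

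For $t_{k-1}\le t<\tau$, set $z=\Sigma_t^{-1/2}(F_t-F_{t_{k-1}})$. By (1), the drift of $|z|^2$ is
$$|z|^2+\sum_i|H_iz-\Gamma e_i|^2\le19|z|^2+18\Delta_t .$$
By Gronwall's inequality and (5), the increments $U_k=F_{t_k}-F_{t_{k-1}}$ satisfy
$$\mathbb E[\,|U_k|_{t_k}^2;\ \tau\ge t_k]\le C\eta^2 . \tag{7}$$

**Step 4: summation over scales.** Put $v=F_{t_0}$. Choose $\alpha_1,\dots,\alpha_m$ proportional to $e^{-k/4}+1/m$, with sum $1/2$. On $\mathcal G$,
$$X-v=\sum_{k=1}^m\alpha_k\Big(Y+\frac{U_k}{\alpha_k}\Big)+\frac12\big(Y+2(F-F_T)\big).$$
If $X-v\notin K$, then one of these $m+1$ points lies outside the convex set $K$.

At time $t_k$ the vector $U_k$ is known, and $Y$ has conditional density at most $2\ell_{t_k}$. Lemma 5, (3), (7) and Hölder's inequality give
$$\mathbb P(Y+U_k/\alpha_k\notin K,\ \mathcal G)\le C\sqrt{N(e^{-k}+\theta)}\,\frac\eta{\alpha_k}+CN^{1/3}\Big(\frac\eta{\alpha_k}\Big)^{4/3}.$$
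The sum over $k$ is at most
$$C\big(\sqrt N\eta+\sqrt{N\theta}\,\eta m^2+N^{1/3}\eta^{4/3}m^{7/3}\big)\le C(\sqrt N\eta+N\theta).$$

For the last point, note that $\operatorname{Cov}_T(F)\le9\Sigma_T$ on $\mathcal G$, and that $e^t\Sigma_t$ is a local martingale up to $\sigma$. Thus
$$\mathbb E[|F-F_T|_0^2;\mathcal G]\le9Ne^{-T}\le9\eta^{11}.$$
So on $\mathcal G$, outside an event of probability $9\eta$, we have $|F-F_T|_0\le\eta^5$. In that case $2(F-F_T)$ lies in the convex hull of $2N$ fixed vectors of $|\cdot|_0$-length $2\eta^4$. By Lemma 5 for $\ell_0$, one of these vectors moves $Y$ out of $K$ with probability at most $CN^{3/2}\eta^4\le C\eta$. Altogether,
$$\mathbb P(X\notin K+v,\ \mathcal G)\le C(\sqrt N\eta+N\theta). \tag{8}$$

**Step 5: a deterministic translation.** For $t\ge t_0$, the process $\pi_t=\int_{(K+v)^c}f_t$ is a martingale. Before $\tau$ its quadratic variation grows at rate at most $4$. So the increment of $\pi$ between $t_0$ and $t\wedge\tau$ has $L^4$ norm at most $C\sqrt t$.

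By optional stopping, $\mathbb E[\pi_{t_0}-\pi_T;\mathcal G]=\mathbb E[\pi_\tau-\pi_{t_0};\ t_0\le\tau<T]$. Split the range of $\tau$ dyadically, and use (6) and Hölder's inequality. This bounds the last expectation by
$$\frac\theta{\theta_*}+5\eta^{3/2}+C\sum_{i\ge0}\Big(\frac{\eta^2}{2^it_0}\Big)^{3/4}(2^it_0)^{1/2}\le C\eta+C_N\theta .$$
With (8), we get $\mathbb E[\pi_{t_0};\mathcal G]\le C\sqrt N\eta+C_N\theta$.

The relative entropy $\int f_t\log(f_t/f)$ has drift $\frac12\operatorname{tr}(\Sigma_t^{-1}\Sigma_t')\le N+\Delta_t$. The one for $g$ has drift $N/2$. So their sum $D$ at time $t_0$ satisfies $\mathbb ED\le CN\eta^2$. Also $\int h_{t_0}\ge1$ by the Prékopa–Leindler inequality, and $\mathbb E\int h_{t_0}\le\int h$. By Markov's inequality, we can fix an outcome in $\mathcal G$ with
$$\pi_{t_0}\le C\sqrt N\eta+C_N\theta,\qquad D\le CN\eta^2,\qquad \log\int h_{t_0}\le C\lambda(1-\lambda)\eta^2 .$$
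For this outcome, Pinsker's inequality gives $\mu(A\setminus(K+v))\le C\sqrt N\eta+C_N\theta$.

Finally, apply (4) and Gibbs' inequality to $f_{t_0},g_{t_0},h_{t_0}$. They give $|\mathsf h(f_{t_0})-\mathsf h(g_{t_0})|\le C\sqrt N\eta$. This entropy difference equals $\xi\cdot v$ up to an error of at most $D$. Hence $|\xi\cdot v|\le C\sqrt N\eta$. Since translation by $v$ multiplies $\mu$ by $e^{-\xi\cdot v}$, the proposition follows. ∎

**Proof of Theorem 1(a).** By symmetry, let $g$ be log-concave, and take $\ell=g$. On $\mathbb R^{n+1}$ use $d\mu=e^{-y}dx\,dy$ and the sets
$$A=\{e^{-y}\le f(x)\},\qquad B=\{e^{-y}\le g(x)\}.$$
Then $B$ is convex, and $(1-\lambda)A+\lambda B\subset\{e^{-y}\le h(x)\}$. Approximate $A$ and $B$ from inside by compact sets of equal measure, the second convex. Proposition 6 with $\theta=0$ gives $v=(v',v'')\in\mathbb R^n\times\mathbb R$ with
$$\|f-e^{-v''}g(\cdot-v')\|_1+|v''|\le C\sqrt{n\varepsilon}.$$
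This proves the claim. ∎

**Proof of Corollary 2.** By approximation, assume that $E$ is smooth and bounded. As $\lambda\to0$,
$$|(1-\lambda)E+\lambda K|=|K|+\lambda(P_K(E)-n|K|)+o(\lambda).$$
Apply Theorem 1(a) to the normalized indicators and let $\lambda\to0$. ∎

## 4. Distance to the convex hull, uniformly in $\lambda$

In this section constants depend only on $N$.

**Proposition 7.** Let $\lambda\le2/3$, and let $A,B\subset\mathbb R^N$ be compact with $|A|=|B|>0$. If $|(1-\lambda)A+\lambda B|\le(1+\lambda\varepsilon)|B|$ and $\varepsilon\le c$, then $|\operatorname{co}B\setminus B|\le C\varepsilon|B|$.

*Proof.* For compact $B$ of positive volume, put
$$\mathcal D(B)=\lambda^{-1}\inf\{|(1-\lambda)A+\lambda B|-|B|:\ A\text{ compact},\ |A|=|B|\}.$$
Put $\mathcal D(B)=0$ if $|B|=0$.

**Step 1: superadditivity.** Take finitely many affine functions with distinct slopes, and let $P_i$ be the cell where the $i$-th is maximal. We claim that
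$$\sum_i\mathcal D(B\cap P_i)\le\mathcal D(B). \tag{9}$$
Discard the indices with $|B\cap P_i|=0$. Given $A$, transport it optimally to the remaining slopes, with masses $|B\cap P_i|$. This gives affine functions with the same slopes whose cells satisfy $|A\cap P_i'|=|B\cap P_i|$. The sets $(1-\lambda)P'_i+\lambda P_i$ lie in the cells of the averaged affine functions, so they overlap only in null sets. This proves (9).

In particular, $\mathcal D(B\cap P)\le\mathcal D(B)$ for every polytope $P$. Also, (9) applies to the subdivision of a simplex into cones from an interior point.

**Step 2: qualitative stability.** We claim that for each $\gamma>0$ there is $\varepsilon_0(N,\gamma)>0$, independent of $\lambda$, such that for $|B|>0$,
$$\mathcal D(B)<\varepsilon_0|B|\ \Longrightarrow\ |\operatorname{co}B|\le(1+\gamma)|B| . \tag{10}$$
For $\lambda$ in any fixed interval $[\lambda_0,2/3]$, this follows from the theorem of Figalli and Jerison [FJ].

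For small $\lambda$, choose $A$ witnessing the hypothesis. Put $A'=(1-\lambda)A$, $B'=\lambda B$ and
$$R=|A'+B'|/|A'|\le(1+\lambda\varepsilon_0)(1-\lambda)^{-N}.$$
If $A',B'$ are finite unions of grid cubes, Plünnecke's inequality [TV, §6.5] gives $X\subset A'$ of positive volume with $|X+B'+B'|\le R^2|X|$. The Brunn–Minkowski inequality then gives
$$|B'+B'|^{1/N}\le(R^{2/N}-1)|A'|^{1/N}.$$
This last inequality extends to compact sets by outer approximation. It yields $|\frac12(B+B)|\le(1+C(\varepsilon_0+\lambda))|B|$. Now apply [FJ] to the pair $(B,B)$ with weight $1/2$.

**Step 3: simplices.** Let $T$ be a simplex with vertices in $B$ and $|T\setminus B|\le|T|/2$. We claim that
$$|T\setminus B|\le C\,\mathcal D(B\cap T). \tag{11}$$
Put $\rho=1/(2N+2)$ and $\gamma=2^{-N}\rho$. If $|T\setminus B|\ge\gamma|T|$, stop. Otherwise $B$ contains a point whose barycentric coordinates are all at least $\rho$, since such points occupy a fraction $2^{-N}$ of $T$. Subdivide $T$ from that point and repeat in each child.

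Every child has relative volume at least $\rho$. So every stopped simplex $S$ satisfies $\gamma\le|S\setminus B|/|S|\le1/2$. Since $\operatorname{co}(B\cap S)=S$, (10) gives $|S|\le C\mathcal D(B\cap S)$.

By (9), it remains to show that almost every point of $T\setminus B$ lies in a stopped simplex. Follow a uniformly random point of $T$. In each block of $N+1$ steps, with conditional probability at least $\rho^{N+1}$, either the process stops or all vertices are replaced in turn. In the second case the new vertices have all barycentric coordinates at least $\rho^2$, so the diameter shrinks by a fixed factor. Thus almost every point that is never stopped is a limit of vertices, and so belongs to the compact set $B$.

**Step 4: conclusion.** Put $K=\operatorname{co}B$ in John position. By (10), we may assume that $|K\setminus B|$ is smaller than any prescribed constant. Choose $o\in B$ with $|o|\le1/2$, and put $K'=o+(3/4)^{1/N}(K-o)$.

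The body $K'$ has distance at least $c$ from $\partial K$, and $B$ meets every ball in $K$ of a fixed small radius. So $K'$ is covered by $C$ simplices with vertices in $B$ and volume at least $c$. By (11), $|K'\setminus B|\le C\mathcal D(B)$.

Let $P$ be a polytope with vertices in $B$ and with $o$ in its interior. Lift $o$ to height $-1$ and the vertices to generic heights near $0$. The lower convex hull triangulates $P$ into simplices $T$ with apex $o$, and (9) applies to this triangulation.

If $|T\setminus B|\le|T|/2$, use (11). Otherwise, $|T\cap K'|\ge\frac34|T|$ gives $|T|\le4|(T\cap K')\setminus B|$. Summing, we get $|P\setminus B|\le C\mathcal D(B)$. Now let $P$ increase to $K$. ∎

For $r<1/N$, differentiation in $\log(a/b)$ gives
$$M_{1/N}(a,b)\ge M_r(a,b)\big(1+c_{N,r}\,\lambda(1-\lambda)\min\{1,\log^2(a/b)\}\big). \tag{12}$$

**Corollary 8.** Let $r<1/N$ and $\lambda\le1/2$. Suppose that compact sets $A,B$ of positive volume satisfy
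$$|(1-\lambda)A+\lambda B|\le M_r(|A|,|B|)+\lambda\gamma\min(|A|,|B|),\qquad\gamma\le c_{N,r}.$$
Then $|\operatorname{co}B\setminus B|\le C_{N,r}\gamma|B|$ and $\inf_v|A\triangle(B+v)|\le C_{N,r}\sqrt\gamma\,|B|$.

*Proof.* By Brunn–Minkowski and (12), $\kappa=(|A|/|B|)^{1/N}=1+O(\sqrt\gamma)$. Apply Proposition 7, and then Proposition 6 with $\xi=0$, to $\kappa^{-1}A$ and $B$ with weight $\lambda/((1-\lambda)\kappa+\lambda)$. Dilation by $\kappa$ about an interior point changes $\operatorname{co}B$ by relative volume $O(\sqrt\gamma)$. ∎

We also need a lemma for gluing convex hulls.

**Lemma 9.** Let $K$ be closed and convex, and let $Z$ be measurable. If $z+D\not\subset K$ for every $z\in Z$, then every measurable set containing $(Z+D)\setminus K$ has volume at least $|Z|$.

*Proof.* By exhausting a countable dense subset of $D$, we may assume that $D$ is finite and ordered. Put $\phi=\operatorname{dist}(\cdot,K)$, and let $d(z)$ be the first maximizer of $\phi(z+d)$. The map $z\mapsto z+d(z)$ is a piecewise translation into $(Z+D)\setminus K$. It suffices to show that it is injective.

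Suppose $z+d=z'+d'=x$, where $d=d(z)$ and $d'=d(z')$. Then $\phi(x\pm(d'-d))\le\phi(x)$, and convexity forces equality for both signs. So $d$ and $d'$ are both maximizers for $z$ and for $z'$. Hence $d=d'$. ∎

## 5. Proofs of Theorems 3 and 1(b)

Constants now depend on $n$ and $p$. We may assume $\lambda\le1/2$ and that $\varepsilon$ is small. By approximation from below and rescaling, we may also assume that $\max g=1$, and that $f$ and $g$ are finite maxima of multiples of indicators of compact sets of positive volume.

For $p=1$, the first bound of Theorem 3 is Proposition 7 applied to the hypographs. For $p>0$, the second bound follows from the case $p=0$. So assume $p<1$.

### 5.1. Matching heights

Put $N=n+1$. On the interval $\{py<1\}$, let $\omega(y)=(1-py)^{1/p}$, or $e^{-y}$ if $p=0$. The function $w=-\omega'=\omega^{1-p}$ is decreasing. Set
$$d\mu=w(y)\,dx\,dy,\quad A=\{\omega(y)\le f(x)\},\quad B=\{\omega(y)\le g(x)\},\quad \Omega=(1-\lambda)A+\lambda B .$$
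These sets are closed upward, $\mu(A)=\mu(B)=1$, and $\mu(\Omega)\le\int h$. The lowest points of $B$ have height $0$.

For $0<m<1$, let $s(m)$ and $t(m)$ be the heights below which $A$ and $B$ have mass $m$. Put $u=(1-\lambda)s+\lambda t$ and $e(m)=\mu(\Omega\cap\{y\le u(m)\})-m$. These functions are locally Lipschitz. With $r=p/(p-1)<1/N$, we have
$$1/w(u)=M_r(1/w(s),1/w(t)).$$
Let $a,b$ be the areas of the sections of $A,B$ at heights $s,t$. Brunn–Minkowski and Hölder's inequality give, almost everywhere,
$$1+e'\ge w(u)\,M_{1/n}(a,b)\,M_1(s',t')\ge w(u)\,M_{1/N}(1/w(s),1/w(t)).$$
So $e$ is nondecreasing, with values in $[0,\lambda(1-\lambda)\varepsilon]$. By (12), the set $\mathcal B$ of $m$ with $w(s)/w(t)\notin[1/2,2]$ has measure at most $C\varepsilon$.

Define $y_j$ by $\omega(y_j)=2^{-j}$, and call $\{y_{j-1}<y\le y_j\}$ the $j$-th slab. Put
$$w_j=w(y_j),\quad B_j=B\cap\{y\le y_j\},\quad K_j=\operatorname{co}B_j,\quad m_j=\mu(B_j),\quad\beta_j=m_j-m_{j-1},$$
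and $A_j=A\cap\{y\le s(m_j)\}$. Upward closedness gives $\beta_{j+1}\ge\beta_j/2$. Since $M_r$ is concave and homogeneous, integration in $m$ gives
$$|(1-\lambda)A_j+\lambda B_j|\le M_r(|A_j|,|B_j|)+\frac{\lambda\varepsilon_j}{w_j},\qquad \varepsilon_j:=\frac{w_j}\lambda\sum_{i=1}^j\frac{e(m_i)-e(m_{i-1})}{w(u(m_i))},$$
where $e(m_0):=0$.

Call $j$ *balanced* if $\mathcal B$ covers at most half of each of $[m_{j-1},m_j]$ and $[m_j,m_{j+1}]$. The unbalanced indices have $\sum\beta_j\le C\varepsilon$. For balanced $j$, both $w(s(m_j))$ and $w(u(m_j))$ are comparable to $w_j$, and $|A_j|,|B_j|\ge c\beta_j/w_j$.

If $j$ is the first balanced index with $j\ge i$, then $w(u(m_i))\ge cw_j$. As the $w_j$ decrease geometrically, it follows that
$$\sum_{j\text{ balanced}}\varepsilon_j\le C\varepsilon. \tag{13}$$

Call $j$ *good* if it is balanced and $\varepsilon_j\le c_0\beta_j$, for a small constant $c_0$. The other indices have $\sum\beta_j\le C\varepsilon$. For good $j$, Corollary 8 gives $v_j$ with
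$$|K_j\setminus B_j|\le C\varepsilon_j/w_j,\qquad |A_j\triangle(B_j+v_j)|\le C\sqrt{\varepsilon/\beta_j}\,|B_j| . \tag{14}$$

If a convex set meets $\{y=0\}$, then its section area divided by $y^n$ is nonincreasing for $y>0$. Halving $\omega$ multiplies $y$ by a factor tending to $2^{\max(-p,0)}$, and $n\max(-p,0)<1$. So there are $j_0\ge3$ and $\rho<1$ with the following property:

(D) For such a convex set and every $j\ge j_0$, its $\mu$-mass in slab $j$ is at most $\rho$ times its mass in slab $j-1$.

Apply (D) to $K_j$ and use (14). After slightly increasing $\rho$, we get $\beta_j\le\rho\beta_{j-1}$ for good $j\ge j_0$. Therefore $\sum_{i>j}\beta_i\le C(\beta_j+\varepsilon)$ for all $j\ge j_0$, and so $\beta_{j_0}\ge c$.

Let $J$ be the first index after $j_0$ with $\beta_J\le C_1\varepsilon$, where $C_1$ is a large constant. Then:

- every $j$ with $j_0\le j<J$ is good;
- the $\beta_j$ decrease geometrically in this range;
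- $\mu(B\setminus B_{J-3})\le C\varepsilon$;
- $J\to\infty$ as $\varepsilon\to0$, uniformly in $f,g,\lambda$.

### 5.2. The $p$-concave approximation

For $j_0\le j<J$, let $\widehat K_j$ be the intersection of the half-spaces that support $K_j$ at points of height at most $y_{j-1}$. It contains $K_j$, agrees with $K_j$ up to height $y_{j-1}$, and is closed upward. Thus $K=\bigcap_j\widehat K_j$ is the lift of a $p$-concave function $\ell$, and $\|g-\ell\|_1=\mu(B\triangle K)$.

Up to height $y_{J-2}$, the mass of $K\setminus B$ is at most $C\sum_jw_j|K_j\setminus B_j|\le C\varepsilon$. Above that height, $K$ has mass at most $C\varepsilon$, by (D) applied to $\widehat K_{J-1}$.

A point of $B_{J-1}\setminus K$ lies in $\widehat K_{j+1}\setminus\widehat K_j$ for some $j_0\le j\le J-2$, and its height then exceeds $y_j$. Fix $j$, and for $k\ge1$ put
$$Z_k=(\widehat K_{j+1}\setminus\widehat K_j)\cap\{y\le y_{j+k}\},\qquad D=K_j\cap\{y\le y_{j-1}\},\qquad \alpha_k=\frac{y_j-y_{j-1}}{y_{j+k}-y_{j-1}} .$$
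The set $\alpha_kZ_k+(1-\alpha_k)D$ lies in $K_{j+1}\cap\{y\le y_j\}$. Each $z\in Z_k$ violates a half-space supporting $K_j$ at some $d\in D$, so $\alpha_kz+(1-\alpha_k)d\notin K_j$. Lemma 9 gives
$$\alpha_k^N|Z_k|\le|K_{j+1}\setminus B_{j+1}|\le C\varepsilon_{j+1}/w_j .$$
The points in question therefore have mass at most
$$\sum_{k\ge1}w_{j+k-1}|Z_k|\le C\varepsilon_{j+1}\sum_{k\ge1}(k+1)^N2^{-k(1-p)+kN\max(-p,0)}\le C\varepsilon_{j+1},$$
because $-1/n<p<1$. Summing with (13) proves $\|g-\ell\|_1\le C\varepsilon$.

### 5.3. A single translation

Now let $p\le0$. Let $\|\cdot\|_j$ be the norm with unit ball $K_j-K_j$; these norms decrease in $j$. We use the elementary bounds
$$\min(1,\|v\|_j)\le\frac{|K_j\setminus(K_j+v)|}{|K_j|}\le N\|v\|_j . \tag{15}$$
The lower bound is seen on chords parallel to $v$. The upper bound holds because, for $\|v\|_j<1$, the set $K_j\cap(K_j+v)$ contains a translate of $(1-\|v\|_j)K_j$.

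Cut $A_{j+1}$ and $B_{j+1}+v_{j+1}$ at height $s(m_j)$. The first becomes $A_j$. The second becomes a set nested with $B_j+v_{j+1}$, and by (14) their volumes differ by at most $C\sqrt{\varepsilon/\beta_j}\,|B_j|$. So the second bound in (14) also holds with $v_{j+1}$ in place of $v_j$.

By (15), $\|v_{j+1}-v_j\|_j\le C\sqrt{\varepsilon/\beta_j}$. Geometric summation gives $\|v_j-v_{j_0}\|_j\le C\sqrt{\varepsilon/\beta_j}$.

Suppose now that $v$ satisfies
$$|A_{j_0}\triangle(B_{j_0}+v)|\le C\sqrt\varepsilon. \tag{16}$$
By (15), the second bound in (14) then holds with $v$ for all $j_0\le j<J$. Upward closedness gives $w_j|B_j|\le Cj\beta_j$. Thus, for every $i\ge j_0$,
$$\mu\big((B\setminus B_i)\setminus(A-v)\big)\le C\sqrt\varepsilon\sum_{j>i}j\rho^{j/2}+C\varepsilon, \tag{17}$$
with $C$ independent of $i$.

**End of the proof of Theorem 3.** Take $v=(v',v'')=v_{j_0+1}$, which satisfies (16). Then (16) and (17) give $\mu(B\setminus(A-v))\le C\sqrt\varepsilon$. If $v''\le0$, then $A-v\subset A-(v',0)$, and we are done.

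Suppose $v''>0$. The sets $S_A=A_{j_0+1}\setminus A_{j_0}$ and $S_B=B_{j_0+1}\setminus B_{j_0}$ have the same mass, which is at least $c$. Also $w\le C$ on $S_A$, and $|S_A\triangle(S_B+v)|\le C\sqrt\varepsilon$. Hence
$$\mu(S_B)\le\mu(S_B+v)+C\sqrt\varepsilon\le(1-c\min(v'',1))\,\mu(S_B)+C\sqrt\varepsilon .$$
So $v''\le C\sqrt\varepsilon$. Raising $B$ by $v''$ removes mass at most $Cv''$, and $\mu((B+v)\setminus A)\le\mu(B\setminus(A-v))$ because $w$ decreases. Therefore $d(f,g)\le C\sqrt\varepsilon$. ∎

**Proof of Theorem 1(b).** Let $p=0$, and let $C_*$ denote absolute constants. Fix a large $i$, and take $\varepsilon$ small in terms of $n$ and $i$. Then $i<J$, $m_i\ge1/2$, and
$$\mu((1-\lambda)A_i+\lambda B_i)\le m_i+\lambda(1-\lambda)\varepsilon,\qquad \mu(K_i\setminus B_i)\le C2^i\varepsilon .$$
Proposition 6, applied with the measure $\mu/m_i$, gives $v=(v',v'')$ with
$$\mu(A_i\triangle(B_i+v))+|v''|\le C_*\sqrt{n\varepsilon}.$$
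Cut both sets at height $s(m_{j_0})$, below which $w\ge c$. The nesting argument above gives (16), with a constant independent of $i$.

We may therefore choose $i=i(n)$, and then $\varepsilon_n$, so that the right side of (17) is at most $\sqrt\varepsilon$. It follows that $\mu((B+v)\setminus A)\le C_*\sqrt{n\varepsilon}$, and hence $d(f,g)\le C_*\sqrt{n\varepsilon}$. Section 5.2 provides a log-concave $\ell$ with $\|g-\ell\|_1\le C\varepsilon\le\sqrt\varepsilon$. ∎
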